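\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathbf M}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}

\begin{document}

\title{Uniqueness of Flat Vortices in the Magnetic\\ Ginzburg--Landau Equations in All Dimensions}
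\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider entire local minimizers of the magnetic Ginzburg--Landau (Abelian--Higgs) energy on $\R^d$. For every $d\ge3$ and every coupling constant $\lambda>0$, we prove that a nontrivial minimizer whose energy density at infinity is close to that of one vortex is the planar axisymmetric vortex, extended trivially in the other variables. The same conclusion holds if the energy grows like $R^{d-2}$ and the vortex set is asymptotically flat with winding number one. A theorem of this kind was previously known only at the critical coupling $\lambda=1$. The proof replaces the monotonicity formula and the Bogomolny decomposition by a gauge-invariant gluing inequality, whose error is controlled by an isoperimetric inequality for integer cochains.
\end{abstract}

\section{Introduction and main result}

Let $\psi:\R^d\to\mathbb C$ be a scalar field and let $A$ be a real one-form. The magnetic Ginzburg--Landau energy of $u=(\psi,A)$ in $\Omega\subset\R^d$ is
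\begin{equation}
\E(u;\Omega):=\int_\Omega e(u),\qquad
e(u):=\frac12\Big\{|\nabla_A\psi|^2+|F|^2+\frac\lambda4(1-|\psi|^2)^2\Big\},
\end{equation}
where $\lambda>0$, $\nabla_A:=\nabla-iA$, $F:=dA$ and $|F|^2:=\sum_{i<j}F_{ij}^2$. The density $e(u)$ is unchanged by the gauge transformations $u^\chi:=(e^{-i\chi}\psi,A-d\chi)$. A configuration with $e(u)\equiv0$ is called a \emph{vacuum}.

For $d=2$, the basic nontrivial critical point is the axisymmetric vortex
\[
U=(\psi_U,A_U)=(f(r)e^{i\theta},a(r)\,d\theta).
\]
Its existence is due to Berger and Chen~\cite{BC}, and its linear stability to Gustafson and Sigal~\cite{GS}. Murakami proved that its profiles are unique~\cite{Mu1}, and then that it is the unique minimizer of winding number one for every $\lambda>0$~\cite{Mu2}. For large $\lambda$ the latter result was obtained earlier by Rivi\`ere~\cite{Ri}. We write $E_1:=\E(U;\R^2)$ and $U_p:=U(\cdot-p)$.

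In the physical dimension $d=3$, this solution describes the cross-section of an Abrikosov flux line or a Nielsen--Olesen string. It is assumed from the outset in that description that the fields do not vary along the line. We ask whether energy minimization forces this, in $\R^3$ and in higher dimensions. Throughout, $d\ge3$ and $k:=d-2$.

\begin{definition}
A smooth pair $u$ on $\R^d$ is a \emph{local minimizer} if $\E(u;\Omega)\le\E(w;\Omega)$ whenever $\Omega$ is bounded and open, $w$ is smooth, and $w-u$ has compact support in $\Omega$. A \emph{flat vortex} is a configuration that is gauge equivalent to $(x,y)\mapsto U(x)$ in some Euclidean coordinates $(x,y)\in\R^2\times\R^k$. The \emph{vortex set} of $u$ is $\V:=\{|\psi|\le1/2\}$.
\end{definition}

Applying~\cite{Mu2} to each plane $\{y=\mathrm{const}\}$ shows that flat vortices are local minimizers. The converse is the codimension-two counterpart of De Giorgi's problem for the Allen--Cahn equation. For that equation, Savin~\cite{Sa} proved that asymptotically flat minimizers are one-dimensional, and Wang~\cite{Wa} gave a variational proof.

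For vortices the question has been studied at the critical coupling $\lambda=1$. Pigati and Stern~\cite{PS} showed that the energy of critical points concentrates on stationary varifolds, and Parise, Pigati and Stern~\cite{PPS} proved convergence of the energy to the area functional. De Philippis, Halavati and Pigati~\cite{DHP} then proved that local minimizers with density at infinity close to $E_1$ are two-dimensional in every dimension. They obtained the same for critical points when $d\le4$.

These works rely on the Bogomolny decomposition and on the pointwise inequality $|F|^2\le\frac\lambda4(1-|\psi|^2)^2$, which gives the monotonicity formula for $R^{-k}\E(u;B_R)$; see~\cite{JT,PS}. For $\lambda\ne1$ this inequality fails already for $U$. Indeed, its two sides have the same integral by the virial identity~\cite[Lemma 2.2]{Mu1}, and they decay at different rates.

Our main result removes the restriction on the coupling constant. We denote by $|B_R^k|$ the volume of a $k$-dimensional ball of radius $R$.

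\begin{theoremA}[Uniqueness]\label{thm:A}
For every $d\ge3$ and $\lambda>0$ there exists $\varepsilon_0>0$ with the following property. If $u$ is a local minimizer on $\R^d$ and
\[
\liminf_{R\to\infty}\frac{\E(u;B_R)}{|B_R^k|}\le(1+\varepsilon_0)E_1,
\]
then $u$ is a vacuum or a flat vortex.
\end{theoremA}

We deduce it from the following analogue of Savin's theorem, in which the constant in the energy bound is arbitrary.

\begin{theoremA}[Flatness]\label{thm:B}
Let $d\ge3$, $\lambda>0$, and let $u$ be a local minimizer on $\R^d$. Suppose that there are radii $R_j\to\infty$ and $k$-dimensional subspaces $P_j$ such that
\[
\sup_jR_j^{-k}\E(u;B_{R_j})<\infty,\qquad
\sup_{z\in\V\cap B_{R_j}}\dist(z,P_j)=o(R_j),
\]
and such that $\psi$ has winding number $\pm1$ on the circle $P_j^\perp\cap\partial B_{R_j/2}$. Then $u$ is a flat vortex.
\end{theoremA}

\begin{remark}
The restriction on the winding number cannot be dropped, as the planar multivortices at $\lambda=1$ show~\cite{JT}. The constant $\varepsilon_0$ is obtained by compactness and is not explicit. Minimality is used in an essential way, and we make no assertion about general critical points.
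\end{remark}

The proof follows the excess-decay scheme of De Giorgi and Allard~\cite{Al}, as do~\cite{Wa,DHP}. Its main ingredient is a gluing inequality (Lemma~\ref{lem:glue}), which plays the role of Luckhaus' lemma~\cite{Lu}. Two configurations are compared in local gauges, and the obstruction to patching these gauges is recorded by an integer cochain. The cost of gluing is the squared local distance between the configurations plus the $\ell^1$-norm of the cochain. The isoperimetric inequality makes the second term small (Lemma~\ref{lem:fill}). This one estimate gives a lower density bound, a Caccioppoli inequality, and the stationarity of blow-down limits (Proposition~\ref{prop:varifold}). The description of vorticity on a lattice is in the spirit of~\cite{ABO}. The only properties of the planar vortex that we import are its decay and the two theorems recalled in Section~3.

Section~2 contains the gluing inequality and its first consequences. Section~3 gives a quantitative form of planar minimality. Theorem~\ref{thm:B} is proved in Section~4, and Theorem~\ref{thm:A} in Section~5.

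We write $z=(x,y)\in\R^2\times\R^k$, $Q_r:=[-r,r]^d$, $Q_r(z):=z+Q_r$ and $K_r:=[-r,r]^k$. Unless otherwise stated, the constants $c,C>0$ and those implicit in $\lesssim$ depend only on $d$ and $\lambda$.

\section{Properties of local minimizers}

Put $\rho:=|\psi|^2$, $D_i:=\partial_i-iA_i$ and $J:=\operatorname{Im}(\bar\psi\nabla_A\psi)$. A local minimizer satisfies
\begin{equation}\label{eq:EL}
\sum_iD_iD_i\psi=-\frac\lambda2(1-\rho)\psi,\qquad \sum_j\partial_jF_{ij}=J_i.
\end{equation}
Consequently the stress tensor
\begin{equation}\label{eq:stress}
S_{ij}:=e(u)\delta_{ij}-\operatorname{Re}(\overline{D_i\psi}D_j\psi)-\sum_lF_{il}F_{jl}
\end{equation}
is divergence free.

\begin{lemma}\label{lem:bounds}
Let $u$ solve \eqref{eq:EL} and suppose that $\liminf_{R\to\infty}R^{-d}\E(u;B_R)=0$. Then $|\psi|\le1$ and $|\nabla_A^l\psi|+|\nabla^lF|\le C_l$ for every $l\ge0$.
\end{lemma}
\begin{proof}
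From \eqref{eq:EL} and $dF=0$ we obtain
\[
\tfrac12\Delta\rho=|\nabla_A\psi|^2-\tfrac\lambda2\rho(1-\rho),\qquad
\Delta F_{ij}=\rho F_{ij}-2\operatorname{Im}(\overline{D_i\psi}D_j\psi).
\]
The function $(\rho-1)^+$ is subharmonic, and its square is at most $Ce(u)$. By the mean value inequality it vanishes.

Next put $g:=\pm F_{ij}+\frac12\rho-\frac12\max\{1,\lambda\}$. Then $\Delta g\ge\rho\big(\pm F_{ij}-\frac\lambda2(1-\rho)\big)$, and the right-hand side is nonnegative where $g>0$. Thus $g^+$ is subharmonic. Since $g^+\le|F|$, it also vanishes, and $F$ is bounded. The remaining bounds follow from interior elliptic estimates in a Coulomb gauge on unit balls.
\end{proof}

From now on, $u$ is a local minimizer satisfying the hypothesis of Lemma~\ref{lem:bounds}. This covers both main theorems. By mollifying $w-u$, we may use competitors $w$ whose scalar field is locally Lipschitz and whose potential and curvature are locally bounded. All configurations in this section have this regularity and satisfy $|\psi|\le1$.

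The next lemma allows us to pay for curvature in $L^1$ instead of $L^2$. It uses de Rham's regularization with a variable radius; compare the truncation of closed forms in~\cite{Sc}.

\begin{lemma}\label{lem:trunc}
Let $\mathcal S$ be a finite union of closed unit lattice cubes, and let $w=(\psi,A)$ satisfy $|\nabla_A\psi|+|F|\le C_0$ outside $\mathcal S$. Put $M:=|\mathcal S|+\int_{\mathcal S}|F|$. Then there exists $w'$, equal to $w$ outside a bounded set, such that for all sufficiently large balls $\Omega$,
\[
\E(w';\Omega)\le\E(w;\Omega\setminus\mathcal S)+CM,\qquad C=C(d,\lambda,C_0).
\]
\end{lemma}
\begin{proof}
Let $O$ be the union of the open unit neighborhood of $\mathcal S$ and of all open balls $B$ of radius at least one with $\int_{B\cap\mathcal S}|F|>|B|$. This set is bounded. By Vitali's lemma, its unit neighborhood has volume at most $CM$.

Set $\varrho(z):=\frac12\dist(z,O^c)$. For $|v|\le1$, the map $\Phi_v(z):=z+\varrho(z)v$ is bi-Lipschitz. Let $A'$ be the average of $\Phi_v^*A$ over the unit ball of vectors $v$. Then $A'=A$ almost everywhere outside $O$, and $dA'$ is the average of $\Phi_v^*F$. For $z\in O$, therefore, $|dA'(z)|$ is bounded by $C$ times the mean of $|F|$ over $B_{\varrho(z)}(z)$.

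If $\varrho(z)<1/4$, this ball does not meet $\mathcal S$. If $\varrho(z)\ge1/4$, then $B_{4\varrho(z)}(z)$ meets $O^c$, so it is not one of the balls used to define $O$. In both cases $|dA'(z)|\le C$.

Finally put $\psi':=\min\{1,\dist(\cdot,O)\}\psi$. Then $w':=(\psi',A')$ has bounded energy density in the unit neighborhood of $O$ and equals $w$ elsewhere.
\end{proof}

A \emph{reference configuration} is a pair $u_0=(\psi_0,A_0)$, with curvature $F_0$, such that $|\nabla_{A_0}\psi_0|+|F_0|\le C_0$ and $\int_K|\psi_0|^2\ge C_0^{-1}$ for every unit lattice cube $K$. Constants involving $u_0$ may depend on $C_0$. It suffices that $u_0$ be defined near the cube under consideration.

Let $\chi$ be Lipschitz and write $(\xi,\alpha):=u^\chi-u_0$. For a function $0\le t\le1$ with $|\nabla t|\le1$, the configuration $w:=u_0+t(\xi,\alpha)$ satisfies
\begin{align*}
\nabla_{A_w}\psi_w&=(1-t)\nabla_{A_0}\psi_0+te^{-i\chi}\nabla_A\psi+it(1-t)\alpha\xi+\xi\nabla t,\\
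F_w&=(1-t)F_0+tF+dt\wedge\alpha,\\
1-|\psi_w|^2&=(1-t)(1-|\psi_0|^2)+t(1-|\psi|^2)+t(1-t)|\xi|^2.
\end{align*}
Since $|\xi|\le2$, convexity gives
\begin{equation}\label{eq:interp}
e(w)\le(1-t)e(u_0)+te(u)+C\big(|\xi|^2+|\alpha|^2+e_t(u)+e_t(u_0)\big),
\end{equation}
where $e_t(u):=|\nabla t\cdot\nabla_A\psi|^2+|\iota_{\nabla t}F|^2$.

We now choose local gauges. For $a\in\Z^d$, let $B_a$ be the ball of radius $d$ about $a$. Let $\alpha_a$ be the primitive of $F-F_0$ in $B_a$ that is divergence free and has zero normal component. The $W^{1,p}$ estimates give $|\alpha_a|\le C$. Write $A-A_0=\alpha_a+d\chi_a$, and choose the additive constant in $\chi_a$ to minimize
\[
\delta_a:=\int_{B_a}|e^{-i\chi_a}\psi-\psi_0|^2+|\alpha_a|^2.
\]
For adjacent $a,a'\in\Z^d$, let $n_{aa'}=-n_{a'a}$ be an integer nearest to the value of $(\chi_a-\chi_{a'})/2\pi$ at the midpoint of the edge. We regard $n$ as an integer $1$-cochain. Its coboundary $dn$ is defined on the unit squares of the lattice.

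\begin{lemma}\label{lem:local}
The following properties hold.
\begin{enumerate}
\item We have $\delta_a\lesssim\inf_\chi\int_{B_a}|u^\chi-u_0|^2$ and $\delta_a\lesssim\E(u;B_a)+\E(u_0;B_a)$.
\item The function $\chi_a-\chi_{a'}-2\pi n_{aa'}$ is bounded by $C$ in $W^{1,\infty}(B_a\cap B_{a'})$, and its squared $H^1$-norm is at most $C(\delta_a+\delta_{a'})$.
\item On each unit square, $|dn|\lesssim\sum_a\delta_a$, where the sum runs over its four vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For any $\chi$, the decomposition $A-A_0-d\chi=\alpha_a+d(\chi_a-\chi)$ is orthogonal in $L^2(B_a)$. The first estimate follows from this and Poincar\'e's inequality. Since $\delta_a\le C$, it suffices to prove the second when the two energies are small. In that case $|\psi|,|\psi_0|\ge1/2$ in $B_a$ by the Lipschitz bounds, and we take $\chi=\arg(\psi/\psi_0)$.

(ii) Put $\phi:=\chi_a-\chi_{a'}$ and $\delta:=\delta_a+\delta_{a'}$. The identity $d\phi=\alpha_{a'}-\alpha_a$ gives the $W^{1,\infty}$ bound, so we may assume that $\delta$ is small. We have
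\[
\|d\phi\|_{L^2}^2+\|(e^{i\phi}-1)\psi_0\|_{L^2}^2\lesssim\delta.
\]
By Poincar\'e's inequality and the lower bound for $\psi_0$, the function $\phi$ lies within $C\sqrt\delta$ of a multiple of $2\pi$ in $H^1$. Being Lipschitz, it is uniformly within $\pi/4$ of this multiple, which is therefore $2\pi n_{aa'}$.

(iii) The four functions $\phi$ associated with a square add up to zero at its center. Hence $|dn|\le C$, and $dn=0$ if the four numbers $\delta_a$ are small.
\end{proof}

For $s\in\mathbb N$, consider the cubical complex $\Sigma_s:=\partial Q_s$ and the layer $T_s:=Q_{s+1}\setminus Q_s$. Define $\zeta_s(z):=\min\{1,(s+1-|z|_\infty)^+\}$ and
\[
\Delta_s:=\sum_{a\in\Sigma_s\cap\Z^d}\delta_a,\qquad
\F_s:=\min_g\sum_{\text{edges }aa'\subset\Sigma_s}|n_{aa'}-g_a+g_{a'}|,
\]
where $g$ ranges over integer-valued functions on the vertices.

\begin{lemma}[Gluing]\label{lem:glue}
With $t:=1-\zeta_s$, we have
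\[
\int\zeta_s\big(e(u)-e(u_0)\big)\le C\Big(\Delta_s+\F_s+\int_{T_s}\big(e_t(u)+e_t(u_0)\big)\Big).
\]
\end{lemma}
\begin{proof}
Replacing $\chi_a$ by $\chi_a-2\pi g_a$, we may assume that $\sum|n_{aa'}|=\F_s$. Let $\Pi$ be the nearest-point projection onto $Q_s$, and let $\phi_a$ be the multilinear hat function at $a$. On $T_s$ put
\[
\chi:=\sum_{a\in\Sigma_s\cap\Z^d}(\phi_a\circ\Pi)\chi_a,
\]
and extend $\chi$ to a compactly supported Lipschitz function. Let $w:=u_0+t(u^\chi-u_0)$. Then $w=u_0$ in $Q_s$ and $w=u^\chi$ outside $Q_{s+1}$.

If $K$ is a unit cube of $T_s$, then $\Pi(K)$ is a face of $K$, and only the vertices of this face contribute to $\chi$ in $K$. Let $\mathcal S$ be the union of those cubes $K$ for which $n\ne0$ on some edge of $\Pi(K)$. Lemma~\ref{lem:local}(ii) gives
\[
|\alpha|\le C\quad\text{in }T_s\setminus\mathcal S,\qquad
\int_{T_s\setminus\mathcal S}|\xi|^2+|\alpha|^2\lesssim\Delta_s.
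\]
In a cube $K\subset\mathcal S$ it gives $|\alpha|\lesssim\sum|n_{aa'}|$, where the sum runs over the edges of $\Pi(K)$. Thus $|\mathcal S|+\int_{\mathcal S}|F_w|\lesssim\F_s$.

We apply Lemma~\ref{lem:trunc} to $w$ and use the resulting configuration as a competitor for $u^\chi$. Estimating $e(w)$ outside $\mathcal S$ by \eqref{eq:interp} proves the assertion.
\end{proof}

\begin{lemma}\label{lem:fill}
The following estimates hold.
\begin{enumerate}
\item For every $\theta>0$ there exists $\eta>0$ such that $\F_s\le\theta s\Delta_s$ whenever $s\ge1/\eta$ and $\Delta_s\le\eta s^{k-1}$.
\item Let $L\ge1$ and $s\ge2L+4$. Suppose that $\E(u;B_a)+\E(u_0;B_a)\le c$ for all vertices $a\in\Sigma_s$ with $|x(a)|\ge L$, where $c$ is sufficiently small. Suppose also that $\psi$ and $\psi_0$ have the same winding number on the loops $\partial[-s,s]^2\times\{y\}$, $y\in\partial K_s$. Then $\F_s\lesssim L\Delta_s$.
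\end{enumerate}
\end{lemma}
\begin{proof}
The complex $\Sigma_s$ is simply connected, and it is bi-Lipschitz equivalent to a round $(k+1)$-sphere of radius $s$, uniformly in $s$. By duality, $n$ is an integral $k$-chain of the dual cell decomposition. Its boundary $Z$ corresponds to $dn$, and so has mass $\M(Z)\lesssim\Delta_s$. The dual $k$-chains with boundary $Z$ correspond precisely to the cochains $n_{aa'}-g_a+g_{a'}$. Hence the deformation theorem at unit scale (\cite[4.2.9]{Fe}, \cite[\S10.3]{Ep}) gives
\[
\F_s\lesssim\M(Y)+\M(Z)
\]
for every integral current $Y$ in $\Sigma_s$ with $\partial Y=Z$.

(i) If $k=1$, then $\Delta_s\le\eta$ forces $dn=0$, and so $\F_s=0$. If $k\ge2$, the isoperimetric inequality~\cite[4.4.2]{Fe} provides $Y$ with $\M(Y)\lesssim\M(Z)^{k/(k-1)}$. Its constant is independent of $s$ by scaling. Thus $\F_s\lesssim(\eta^{1/(k-1)}s+1)\Delta_s$.

(ii) The cycle $Z$ is supported in $\{|x|\le L+2\}\times\partial K_s$. The homotopy $(x,y)\mapsto(\tau x,y)$, $0\le\tau\le1$, gives $Z=\partial Y+Z_0$. Here $\M(Y)\lesssim L\,\M(Z)$, and $Z_0$ is a cycle in the $(k-1)$-sphere $\{0\}\times\partial K_s$.

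By the constancy theorem, $Z_0$ has constant multiplicity on each component of this sphere. Up to sign, the multiplicity is the sum of $dn$ over a square $[-s,s]^2\times\{y\}$ with $y\in\partial K_s\cap\Z^k$, that is, the sum of $n$ along its boundary. At the vertices of this boundary, $\chi_a$ is uniformly close to a branch of $\arg(\psi/\psi_0)$ in $B_a$. The sum is therefore the difference of the winding numbers, up to sign. Hence $Z_0=0$.
\end{proof}

\begin{lemma}\label{lem:clear}
There exists $\eta_0>0$ such that the following properties hold.
\begin{enumerate}
\item If $z\in\V$ and $r\ge1$, then $\E(u;Q_r(z))\ge\eta_0r^k$.
\item For every $z$, we have $e(u)(z)\le Ce^{-c\dist(z,\V)}$. In particular, $u$ is a vacuum if $\V=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $z=0$ and $u_0=(1,0)$.

(i) Suppose that $\E(u;Q_r)\le\eta r^k$ with $r$ large. By Lemma~\ref{lem:local}(i) and averaging, there is an integer $s\in[r/2,3r/4]$ with $\Delta_s+\E(u;T_s)\lesssim\eta r^{k-1}$. Lemmas~\ref{lem:glue} and~\ref{lem:fill}(i) give
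\[
\E(u;Q_{r/2})\le C(r^{-1}+\theta)\eta r^k\le\eta(r/2)^k,
\]
provided that $\eta\le\eta_1$ and $r\ge r_0$, for suitable constants $\eta_1>0$ and $r_0\ge2$. Iterating, we obtain $\E(u;Q_1)\le\eta r_0^k$. This bound is immediate if $1\le r\le r_0$. For small $\eta$ it contradicts $|\psi(0)|\le1/2$ and the Lipschitz bound for $|\psi|$.

(ii) If $Q_{s+2}\cap\V=\emptyset$, we use \eqref{eq:interp} with $\chi=\arg\psi$ and $t=1-\zeta_s$. Then $|\xi|^2+|\alpha|^2\lesssim e(u)$, so minimality gives $\E(u;Q_s)\le C\E(u;T_s)$. Therefore
\[
\E(u;Q_s)\le\frac C{C+1}\E(u;Q_{s+1}).
\]
Since $e(u)$ is bounded, iteration shows that $\E(u;Q_1)\le Ce^{-c\dist(0,\V)}$. The pointwise estimate follows, with a smaller $c$, because $e(u)$ is Lipschitz.
\end{proof}

\section{Properties of planar configurations}

In this section $v=(\psi,A)$ is a configuration on $\R^2$, $B:=\curl A$, and $\E(v):=\E(v;\R^2)$. The vortex $U$ has a positive magnetic field, and $e(U)$ decays exponentially~\cite[Lemmas 2.1 and 2.2]{Mu1}. We use the following two results, which are valid for every $\lambda>0$.

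\begin{theorem}[Murakami {\cite[Theorem A]{Mu2}}]\label{thm:Mu}
Among pairs in $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$ of finite energy and winding number one, the minimizers of $\E$ are exactly the configurations gauge equivalent to some $U_p$.
\end{theorem}

\begin{theorem}[Gustafson--Sigal {\cite{GS}}]\label{thm:GS}
The Hessian of $\E$ at $U$ is bounded below by a positive multiple of the squared $L^2$-norm on the $L^2$-orthogonal complement of the gauge modes $(i\gamma\psi_U,d\gamma)$ and the translation modes $(D_j\psi_U,\iota_{e_j}dA_U)$, $j=1,2$.
\end{theorem}

We first treat the other winding numbers. The next lemma is a form of the unwinding step of~\cite{Mu2}. We prove the version that we need, using the uncrossing argument familiar from minimum odd cuts~\cite{PR}.

\begin{lemma}\label{lem:unwind}
Let $v$ be smooth and of finite energy, with $|\psi|\to1$ at infinity and winding number $N\ne0$. Then $\E(v)\ge E_1$, and the inequality is strict if $|N|\ge2$.
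\end{lemma}
\begin{proof}
Suppose first that all zeros of $\psi$ are nondegenerate. The vector field $X:=J/\rho$ is then locally integrable, and $\curl X=2\pi\sum_jd_j\delta_{z_j}-B$, where $d_j$ is the degree of the zero $z_j$. For a bounded set $G$ of finite perimeter whose boundary contains no zero, put
\[
\mathfrak c(G):=\int_{\partial^*G}|X|+\int_G|B|\ \ge\ 2\pi\Big|\sum_{z_j\in G}d_j\Big|.
\]
We claim that there is a zero $z_*$ such that $\mathfrak c(G)\ge2\pi$ whenever $z_*\in G$. Otherwise the zeros can be covered by sets with $\mathfrak c<2\pi$. Choose such a cover with the least number of incidences between zeros and sets. Since
\[
\mathfrak c(G\setminus G')+\mathfrak c(G'\setminus G)\le\mathfrak c(G)+\mathfrak c(G'),
\]
one of any two sets sharing a zero could be replaced by its difference with the other. Thus every zero belongs to exactly one set. Each set has total degree zero, which contradicts $N\ne0$.

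By the claim and the coarea formula,
\[
2\pi|h(z_*)|\le\int|X||\nabla h|+|B||h|\qquad\text{for all }h\in C_c^\infty(\R^2).
\]
The Hahn--Banach theorem provides $X'$ and $B'$ with $|X'|\le|X|$, $|B'|\le|B|$ and $\curl X'=2\pi\delta_{z_*}-B'$. Choose $A'\in H^1_{\mathrm{loc}}$ with $\curl A'=B'$. Then $X'+A'$ is the gradient of a phase $\vartheta$ that winds once around $z_*$. The pair $v':=(|\psi|e^{i\vartheta},A')$ belongs to $H^1_{\mathrm{loc}}$, has winding number one, and satisfies
\begin{equation}\label{eq:unwind}
|\psi'|=|\psi|,\qquad |B'|\le|B|,\qquad \|\nabla_{A'}\psi'\|_{L^2}\le\|\nabla_A\psi\|_{L^2}.
\end{equation}

For general $v$, we perturb $\psi$ in a fixed disk so that its zeros become nondegenerate, and we pass to a weak $H^1_{\mathrm{loc}}$ limit of the pairs $v'$. The limit satisfies \eqref{eq:unwind}. Its winding number is one because $|\psi|\ge1/2$ outside a fixed disk. Theorem~\ref{thm:Mu} now gives $\E(v)\ge\E(v')\ge E_1$.

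If equality holds, then $v'$ is a vortex and $|B|=|B'|>0$. By continuity $B=\pm B'$. The total flux of $v$ is then $\pm2\pi$, and so $|N|=1$.
\end{proof}

Let $\mathcal C$ be the class of smooth planar configurations of finite energy that satisfy the bounds of Lemma~\ref{lem:bounds}, with fixed constants $C_l$. In this class $|\psi|\to1$ at infinity. For two planar configurations, put
\[
\mathsf d(v,v_0):=\inf_\chi\|v^\chi-v_0\|_{L^2}.
\]
In the gauge given by parallel transport along the direction of translation, the curve $p\mapsto U_p$ is differentiable in $L^2$, and its derivative is a translation mode. In particular, $\mathsf d(U_p,U_{p'})\lesssim|p-p'|$.

In any dimension, the \emph{vorticity} is the closed two-form $\mathcal J:=F+dJ$, that is,
\begin{equation}\label{eq:jac}
\mathcal J_{ij}=(1-\rho)F_{ij}+2\operatorname{Im}(\overline{D_i\psi}D_j\psi).
\end{equation}
If a planar configuration of winding number $N$ is a vacuum outside a disk, then $\int\mathcal J_{12}=2\pi N$. For $N=1$ we define its \emph{barycenter} by $b:=\frac1{2\pi}\int x\,\mathcal J_{12}\dd x$.

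\begin{proposition}\label{prop:stab}
There exists $\delta_0>0$ such that the following holds. Let $v\in\mathcal C$ have winding number $N\ne0$, and suppose that $W:=\E(v)-E_1\le\delta_0$. Then $|N|=1$. If $N=1$, there are $p$ and $\chi$ such that $w=(\xi,\alpha):=v^\chi-U_p$ satisfies
\[
\|w\|_{L^\infty}\le\tfrac14,\qquad \int|w|_1^2\lesssim W,\qquad
|w|_1:=|\xi|+|\nabla_{A_{U_p}}\xi|+|\alpha|+|\nabla\alpha|.
\]
If, in addition, $v$ is a vacuum outside a disk, then $|b-p|^2+\mathsf d(v,U_b)^2\lesssim W$.
\end{proposition}
\begin{proof}
We argue in three steps.

\textbf{Step 1.} We show that $|N|=1$ for small $W$, and that $\inf_p\mathsf d(v,U_p)\to0$ as $W\to0$ when $N=1$. Let $v_j\in\mathcal C$ have nonzero winding numbers and energies tending to $E_1$. The sets $\{|\psi_j|\le1/2\}$ are covered by a bounded number of unit disks. After passing to a subsequence, these disks form clusters of bounded diameter whose mutual distances tend to infinity.

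Around each cluster, $v_j$ converges locally smoothly, modulo gauge, to a configuration of positive energy. The sum of these energies is at most $E_1$, and at least one limit has nonzero winding number. By Lemma~\ref{lem:unwind}, there is only one cluster, and its limit has energy $E_1$ and winding number $\pm1$.

In the positive case the limit is a vortex $U_p$, by Theorem~\ref{thm:Mu}. Since the energies converge, the energy of $v_j$ outside a large disk about the cluster is uniformly small. We use the local convergence inside this disk and the gauge $\chi=\arg(\psi_j/\psi_{U_p})$ outside it. The two gauges are close modulo $2\pi$ on an annulus, so they can be patched. Hence $\inf_p\mathsf d(v_j,U_p)\to0$.

\textbf{Step 2.} We prove the quantitative estimate. By the direct method, choose $p$ and $\chi$ to minimize $\|v^\chi-U_p\|_{L^2}$. Varying $\chi$ and $p$ shows that $w$ is orthogonal to the gauge and translation modes of $U_p$. In particular, $|\operatorname{div}\alpha|\le|\xi|$.

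Thus $\operatorname{div}\alpha$ and $\curl\alpha$ are bounded and square integrable. It follows that $\alpha$ is uniformly H\"older continuous, that $|\xi|$ is uniformly Lipschitz, and that $|w|_1\in L^2$. By Step~1, $\|w\|_{L^\infty}\to0$ as $W\to0$. If $\mathcal Q$ denotes the Hessian, expansion of the energy gives
\[
W\ge\tfrac12\mathcal Q(w)-C\|w\|_{L^\infty}\int|w|_1^2.
\]
The bound for $\operatorname{div}\alpha$ implies $\mathcal Q(w)\ge c\int|w|_1^2-C\int|w|^2$. Together with Theorem~\ref{thm:GS}, this yields $\mathcal Q(w)\ge c\int|w|_1^2$, and the estimate follows.

\textbf{Step 3.} We locate the barycenter. Writing $\nabla_0$ for the covariant gradient of $U_p$, a direct calculation gives
\[
\mathcal J_{12}(v)-\mathcal J_{12}(U_p)
=\curl\Big((1-\rho)\alpha+2\operatorname{Im}(\bar\xi\nabla_0\psi_{U_p})+\operatorname{Im}(\bar\xi\nabla_0\xi)\Big).
\]
The vector field in parentheses has $L^1$-norm at most $C\sqrt W$. Multiplying by $x$ and integrating by parts, we obtain $|b-p|\lesssim\sqrt W$. The estimate for $\mathsf d(v,U_b)$ follows from the triangle inequality.
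\end{proof}

\section{Proof of uniqueness for flat minimizers}

We call a choice of Euclidean coordinates $(x,y)$ a \emph{frame}. Let $1\le L\le r/8$. We say that $u$ is \emph{$(r,L)$-flat of degree $N$} in a frame if
\[
\V\cap Q_{2r}\subset\{|x|\le L\}
\]
and $\psi$ has winding number $N$ on the circles $\{|x|=r\}\times\{y\}$, $y\in K_{2r}$. In this case Lemma~\ref{lem:clear}(ii) gives
\begin{equation}\label{eq:tail}
e(u)\le Ce^{-c(|x|-L)}+Ce^{-cr}\qquad\text{in }Q_r\cap\{|x|\ge L\}.
\end{equation}

We cut off $1-|\psi|$ and $J/\rho$ smoothly in $\{r/2\le|x|\le r/2+1\}$, keeping the phase of $\psi$. This produces a configuration $\tilde u$ on $\R^2\times K_r$ that equals $u$ for $|x|\le r/2$ and is a vacuum for $|x|\ge r/2+1$. Its slices $\tilde u(\cdot,y)$ belong to $\mathcal C$, and $e(\tilde u)-e(u)=O(e^{-cr})$ in $Q_r$. Powers of $r$ will be absorbed into such errors.

Write $e=e_x+e_y$, where $e_x$ is the energy density of the slice and $e_y$ collects the terms that involve a $y$-direction. Let $E_N$ be the infimum of the energy over smooth planar configurations of winding number $N$ that satisfy $|\psi|\le1$ and are vacua outside a disk. This agrees with our earlier notation for $N=1$. Moreover $E_0=0$, and $E_N\ge E_1$ for $N\ne0$ by Lemma~\ref{lem:unwind}. The \emph{excess density} is
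\begin{equation}\label{eq:omega}
\omega(y):=\int_{\R^2}e(\tilde u)\dd x-E_N\ \ge\ \int_{\R^2}e_y(\tilde u)\dd x\ \ge\ 0.
\end{equation}

\begin{lemma}\label{lem:small}
Suppose that $u$ is $(r_j,L_j)$-flat of degree $N$ in a sequence of frames, with $L_j/r_j\to0$ and $\E(u;Q_{r_j})\le\Lambda r_j^k$. Then $\int_{K_{r_j/2}}\omega=o(r_j^k)$.
\end{lemma}
\begin{proof}
We drop the index $j$. Fix $\varepsilon>0$ and a configuration as in the definition of $E_N$ with energy at most $E_N+\varepsilon$. After a small perturbation, its scalar field has finitely many zeros. Its extension $u_0$, independent of $y$, is then a reference configuration. In this proof the constants may depend on $u_0$ and $\Lambda$.

By averaging, choose $s\in[r/2,3r/4]$ with $\Delta_s+\int_{T_s}(e(u)+e(u_0))\le Cr^{k-1}$. By \eqref{eq:tail}, Lemma~\ref{lem:fill}(ii) applies with $L+C$ in place of $L$, and gives $\F_s\le CLr^{k-1}$. Since $\zeta_s$ depends only on $y$ for $|x|\le r/2$, Lemma~\ref{lem:glue} yields
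\[
\int_{K_{r/2}}\omega\le\varepsilon|K_r|+CLr^{k-1}.
\]
We let $j\to\infty$ and then $\varepsilon\to0$.
\end{proof}

For the rest of this section $N=1$ and $r$ is large. Define
\begin{equation}\label{eq:X}
X(r):=\E(u;Q_r)-E_1|K_r|+\frac1r=\int_{K_r}\omega+\frac1r+O(e^{-cr}).
\end{equation}
The term $1/r$ only serves to absorb exponentially small errors. Let $b(y)$ be the barycenter of $\tilde u(\cdot,y)$, and let $\hat b(y)$ be its projection onto the disk $\{|x|\le2L\}$.

\begin{lemma}\label{lem:center}
Let $u$ be $(r,L)$-flat of degree one. Then the following properties hold.
\begin{enumerate}
\item For every $y\in K_r$ and every $\ell\in\R^2$ with $|\ell|\lesssim L$,
\begin{align}
\Big|\int x\,e(\tilde u)\dd x-E_1b\Big|&\lesssim\sqrt\omega+r\omega,\label{eq:m1}\\
\int|x-\ell|^2e(\tilde u)\dd x&\lesssim|\hat b-\ell|^2+1+L^2\omega,\label{eq:m2}\\
|\hat b|^2&\lesssim\int|x|^2e(\tilde u)\dd x+1+L^2\omega.\label{eq:m3}
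\end{align}
\item There is a map $p:K_r\to\R^2$ with $|p|\le2L$ and $|\nabla p|\le C$ such that
\[
\nu:=\omega+|\nabla p|^2+\mathbf 1_{\{p\ne\hat b\}}\quad\text{satisfies}\quad\int_{K_r}\nu\lesssim X(r).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose first that $\omega(y)>\delta_0$. The slice then has total energy $E_1+\omega\lesssim\omega$, and $|b|\lesssim r\omega$. All three estimates follow from this and \eqref{eq:tail}.

If $\omega(y)\le\delta_0$, let $p_0$ and $w$ be given by Proposition~\ref{prop:stab}. Since $\|w\|_{L^\infty}\le1/4$, the point $(p_0,y)$ lies in $\V$. Hence $|p_0|\le L$ and, after decreasing $\delta_0$, we have $\hat b=b$. Moreover,
\[
|e(\tilde u)-e(U_{p_0})|\lesssim e^{-c|x-p_0|}|w|_1+|w|_1^2+e_y(\tilde u),
\]
and the last two terms have integral at most $C\omega$. The symmetry of $e(U_{p_0})$ about $p_0$ and the bound $|b-p_0|\lesssim\sqrt\omega$ give \eqref{eq:m1}. For \eqref{eq:m2} we use the last display in $\{|x|\le2L\}$ and \eqref{eq:tail} outside. Finally, the unit disk about $p_0$ carries energy at least $c$, which gives \eqref{eq:m3}.

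(ii) Since $d\mathcal J=0$, a $y$-derivative of $\mathcal J_{12}$ is a sum of $x$-derivatives of the mixed components of $\mathcal J$. Integration by parts and \eqref{eq:jac} give
\[
|\nabla\hat b|\le|\nabla b|\lesssim\Big(\int e(\tilde u)\dd x\Big)^{1/2}\Big(\int e_y(\tilde u)\dd x\Big)^{1/2}\lesssim\sqrt\omega+\omega.
\]
The Lipschitz truncation of $\hat b$ by means of the maximal function~\cite[Chapter 6]{EG} is a map $p$ with $|\nabla p|\le C$ and
\[
|\{p\ne\hat b\}|\lesssim\int_{\{|\nabla\hat b|>1\}}|\nabla\hat b|\lesssim X(r).
\]
Projecting onto the disk, we may assume that $|p|\le2L$. Almost everywhere on $\{p=\hat b\}$ we have $|\nabla p|^2\lesssim\min\{1,\omega+\omega^2\}\lesssim\omega$. This proves (ii).
\end{proof}

\begin{lemma}\label{lem:main}
For every $\theta\in(0,1)$ there exist $\eta>0$ and $C_\theta$ with the following property. Let $u$ be $(r,L)$-flat of degree one, with $L\le\eta r$ and $X(r)\le\eta r^k$.
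\begin{enumerate}
\item For every $x_0\in\R^2$ with $|x_0|\le2L$,
\[
X(r/2)\le\theta X(r)+\frac{C_\theta}{r^2}\int_{K_r}|\hat b-x_0|^2+\frac Cr.
\]
\item There is a map $h:K_r\to\R^2$, harmonic in the interior, such that
\[
\int_{K_r}|\nabla h|^2\le CX(r),\qquad\int_{K_r}|\hat b-h|^2\le\theta r^2X(r).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $X:=X(r)$, and note that $r\ge1/\eta$. By Lemma~\ref{lem:center}(ii),
\begin{equation}\label{eq:pb}
\int_{K_r}|p-\hat b|^2\lesssim L^2X\le\eta^2r^2X.
\end{equation}

\textbf{Step 1.} We construct a reference configuration for (i). Divide $[r/2,3r/4]$ into $\lceil1/\theta\rceil$ equal intervals. One of them, say $[s_1,s_2]$, satisfies $\int_{K_{s_2}\setminus K_{s_1}}\nu\lesssim\theta X$. Choose an integer $s$ in its last third, at distance at least $2d$ from the ends of that third, such that
\begin{equation}\label{eq:layer}
\int_{\{\dist(y,\partial K_s)\le2d\}}\nu\lesssim X/r.
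\end{equation}
Let $\phi$ equal one on $K_{s_1}$, vanish outside $K_{(2s_1+s_2)/3}$, and satisfy $|\nabla\phi|\lesssim1/(\theta r)$. Put $q:=\phi x_0+(1-\phi)p$. If $\eta\le\theta$, then $|\nabla q|\le C$, and
\begin{equation}\label{eq:q}
\int_{K_{s+1}}|\nabla q|^2\lesssim\theta X+(\theta r)^{-2}\int_{K_r}|p-x_0|^2.
\end{equation}
Let $u_0$ be the pullback of $U$ under $(x,y)\mapsto x-q(y)$. This is a reference configuration. Its slices are the vortices $U_{q(y)}$, and $\int e_y(u_0)\dd x\lesssim|\nabla q|^2$.

\textbf{Step 2.} We show that $\Delta_s\lesssim X/r$. The vertices with $|x(a)|>r/4$ contribute $O(e^{-cr})$. All other vertices of $\Sigma_s$ lie over lattice points $y_*\in\partial K_s$. Fix such a point and let $\mathcal B\subset\R^k$ be the ball of radius $d$ about it. Then $q=p$ in $\mathcal B$. We claim that
\begin{equation}\label{eq:column}
\sum_{y(a)=y_*,\ |x(a)|\le r/4}\delta_a\lesssim\int_{\mathcal B}\nu.
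\end{equation}
By Lemma~\ref{lem:local}(i), the left-hand side is always at most $C+C\int_{\mathcal B}\nu$. We may therefore assume that $\int_{\mathcal B}\nu$ is small.

Let $v$ be either $\tilde u$ or $u_0$, and let $y_0\in\mathcal B$. Any gauge on the slice $y=y_0$ extends to a gauge in which the potential vanishes in the direction $y-y_0$. Regard $v(\cdot,y_0)$ as a configuration independent of $y$. In this gauge, integration along segments gives
\[
|v(x,y)-v(x,y_0)|^2\lesssim\int_0^1e_y(v)\big(x,y_0+\tau(y-y_0)\big)\dd\tau.
\]
The integral of the right-hand side over $(x,y,y_0)\in\R^2\times\mathcal B\times\mathcal B$ is at most $C\int_{\mathcal B}\nu$.

By Chebyshev's inequality, we can choose $y_0$ such that $p(y_0)=\hat b(y_0)$, such that $\omega(y_0)\le C\int_{\mathcal B}\nu\le\delta_0$, and such that the integrals over $(x,y)$ are at most $C\int_{\mathcal B}\nu$ for both choices of $v$. Then $p(y_0)=b(y_0)$, and Proposition~\ref{prop:stab} gives
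\[
\mathsf d\big(\tilde u(\cdot,y_0),u_0(\cdot,y_0)\big)^2\lesssim\omega(y_0).
\]
Hence $\int_{\R^2\times\mathcal B}|\tilde u^\chi-u_0|^2\lesssim\int_{\mathcal B}\nu$ for some $\chi$. Lemma~\ref{lem:local}(i) now proves \eqref{eq:column}. Summing over $y_*$ and using \eqref{eq:layer}, we obtain $\Delta_s\lesssim X/r$.

\textbf{Step 3.} We prove (i). Since $\Delta_s\lesssim\eta r^{k-1}$, Lemma~\ref{lem:fill}(i) gives $\F_s\lesssim\theta X$ for small $\eta$. In $T_s\cap\{|x|\le r/4\}$ the vector $\nabla t$ points in a $y$-direction, so $e_t\lesssim e_y$ there. By \eqref{eq:omega} and \eqref{eq:layer}, the last term in Lemma~\ref{lem:glue} is at most $CX/r$. Consequently,
\[
\int_{K_{r/2}}\omega\lesssim\int_{K_{s+1}}|\nabla q|^2+\theta X+X/r.
\]
We insert \eqref{eq:q} and \eqref{eq:pb} and take $\eta$ small in terms of $\theta$. This gives (i) with $C\theta$ in place of $\theta$,, which suffices because $\theta$ is arbitrary.

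\textbf{Step 4.} We prove (ii). Let $\phi(y)$ be smooth and compactly supported in the interior of $K_r$, and let $i\in\{1,2\}$. We test $\operatorname{div}S=0$ with the vector field $\phi e_i-x_i\nabla\phi$, cut off near $|x|=r/2$. The mixed components of $S$ cancel, so that
\[
\int_{|x|\le r/2}x_i\sum_{l,m\ge3}S_{lm}\,\partial_l\partial_m\phi=O(e^{-cr})\|\phi\|_{C^2}.
\]
For $l,m\ge3$ we have $|S_{lm}-e\delta_{lm}|\lesssim e_y$. Also $\int|b-p|\lesssim rX$, because $|b|\lesssim r(1+\omega)$ and $b=p$ outside a set of measure $CX$. Using \eqref{eq:m1}, we obtain
\[
\Big|\int p\,\Delta\phi\Big|\lesssim\|\nabla^2\phi\|_{L^\infty}\big(r^{k/2}\sqrt X+rX\big)+O(e^{-cr})\|\phi\|_{C^2}.
\]
Let $\bar p$ be the mean of $p$, and define $g(y):=(p(ry)-\bar p)/(r\sqrt{X/r^k})$ on $K_1$. Then $\|g\|_{H^1}\le C$, and
\[
\Big|\int g\,\Delta\phi\Big|\lesssim\big(r^{-1}+\sqrt{X/r^k}\big)\|\phi\|_{C^2}\lesssim\sqrt\eta\,\|\phi\|_{C^2}
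\]
for all test functions in $K_1$. By Rellich's theorem and Weyl's lemma, if $\eta$ is sufficiently small, then $g$ is as close in $L^2$ as we wish to a harmonic map of $H^1$-norm at most $C$. Scaling back and using \eqref{eq:pb} proves (ii).
\end{proof}

We now allow the frame to change. Put
\[
H(r):=r^{-k-2}\int_{Q_r}|x|^2e(u),\qquad
\Phi(r):=r^{-k}|X(r)|+H(4r)+r^{-2},
\]
where $X(r)$ is defined by the first expression in \eqref{eq:X}. If $z\in\V\cap Q_{2r}$ and $|x(z)|\ge4$, then Lemma~\ref{lem:clear}(i), applied to $Q_{|x(z)|/4}(z)$, gives $|x(z)|^{k+2}\lesssim r^{k+2}H(4r)$. Hence
\begin{equation}\label{eq:L}
\V\cap Q_{2r}\subset\{|x|\le L\},\qquad L:=C\,\Phi(r)^{1/(k+2)}r.
\end{equation}
In particular, $u$ is $(r,L)$-flat when $\Phi(r)$ is small. Primes will refer to a second frame.

\begin{lemma}\label{lem:tilt}
Suppose that $\Phi:=\Phi(r)$ is sufficiently small and that the degree is one. Let a second frame be obtained by a rotation of size $\tau\lesssim\Phi^{1/2}$ and a translation of size at most $CL$. Then $u$ is $(s,C'L)$-flat of degree one in that frame for $8C'L\le s\le r/4$, and $X'(r/8)\lesssim r^k\Phi$.
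\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:L}, since $\tau r\lesssim L$. For the second, note that in $Q_r$
\[
y'=Oy-y_*+O(\tau|x|+\tau^2r)
\]
for an orthogonal matrix $O$ close to the identity and a vector $|y_*|\lesssim L$. Let $0\le\phi\le1$ equal one on $K_{r/8}$, vanish outside $K_{r/4}$, and satisfy $|\nabla\phi|\lesssim1/r$. By \eqref{eq:omega} in the two frames,
\begin{align*}
X'(r/8)&\le\int_{Q_r}\phi(y')e(u)-E_1\int\phi+C/r,\\
\int_{Q_r}\phi(Oy-y_*)e(u)-E_1\int\phi&\le X(r).
\end{align*}
The two integrals over $Q_r$ differ by at most
\[
\frac Cr\int_{Q_r}(\tau|x|+\tau^2r)e(u)\lesssim r^k\big(\tau H(4r)^{1/2}+\tau^2\big)\lesssim r^k\Phi.\qedhere
\]
\end{proof}

Fix a point $z_0\in\V$. We call a frame \emph{centered at scale $r$} if $y(z_0)=0$ and $|x(z_0)|\le r$.

\begin{proposition}\label{prop:decay}
There exist $\gamma\in(0,1)$ and $\Phi_0>0$ with the following property. Suppose that a frame is centered at scale $r$, that $\Phi(r)\le\Phi_0$, and that the degree is one. Then there is a frame centered at scale $\gamma r$, in which the degree is one and
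\[
\Phi'(\gamma r)\le\tfrac12\Phi(r)+Cr^{-2}.
\]
The rotation between the two frames has size at most $C\Phi(r)^{1/2}$.
\end{proposition}
\begin{proof}
Write $\Phi:=\Phi(r)$. We shall choose $\gamma\le1/32$ as a power of $1/2$, and then $\Phi_0$ small in terms of $\gamma$. Apply Lemma~\ref{lem:main}(ii) with $\theta=\gamma^{k+4}$, and let $\ell$ be the first-order Taylor polynomial of $h$ at the origin. Interior estimates give
\[
|\nabla\ell|^2\lesssim\Phi,\qquad |\ell|\lesssim L\ \text{ in }K_r,\qquad
|h-\ell|^2\lesssim s^4r^{-2}\Phi\ \text{ in }K_{2s}\quad(s\le r/8).
\]
Choose the new frame so that $\{x'=0\}$ is the graph of $\ell$ and its origin is the orthogonal projection of $z_0$ onto this graph. This can be done with a rotation of size $C|\nabla\ell|$. Since $|x(z_0)|\le L$, Lemma~\ref{lem:tilt} applies, and the new frame is centered at scale $\gamma r$.

We have $|x'|\le|x-\ell(y)|$. Also $Q_s'\subset\{|x|\le r/2\}\times K_{2s}$ for $\gamma r\le s\le r/8$. Integrating \eqref{eq:m2} over $K_{2s}$, we obtain in this range
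\begin{equation}\label{eq:H}
H'(s)\lesssim\frac{s^2}{r^2}\Phi+\gamma^{-k-2}\Big(\theta+\frac{L^2}{r^2}\Big)\Phi+s^{-2}
\lesssim\frac{s^2}{r^2}\Phi+s^{-2}.
\end{equation}

Put $\varepsilon(s):=s^{-k}X'(s)$. Lemma~\ref{lem:tilt} gives $\varepsilon(r/8)\lesssim\Phi$. By \eqref{eq:X} and $\omega'\ge0$, it also gives $\varepsilon(s)\le C_\gamma\Phi$ throughout the same range. Thus Lemma~\ref{lem:main}(i) applies in the new frame, with $x_0=0$ and with $2^{-k-4}$ in place of $\theta$. Using \eqref{eq:m3} and the smallness of $L/s$, we obtain
\[
\varepsilon(s/2)\le\tfrac18\varepsilon(s)+C\big(H'(s)+s^{-2}\big)\qquad(2\gamma r\le s\le r/8).
\]
Iteration from $s=r/8$, together with \eqref{eq:H}, yields
\[
\varepsilon(\gamma r)\lesssim\gamma^3\Phi+\sum_{j\ge1}8^{-j}\big(4^j\gamma^2\Phi+(\gamma r)^{-2}\big)\lesssim\gamma^2\Phi+(\gamma r)^{-2}.
\]
By \eqref{eq:H}, the same bound holds for $H'(4\gamma r)$. Hence $\Phi'(\gamma r)\le C_1\gamma^2\Phi+C_1(\gamma r)^{-2}$, with $C_1$ independent of $\gamma$. It remains to require $C_1\gamma^2\le1/2$.
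\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We first find a frame in which the excess is $O(r^{k-2})$. We then show that it vanishes.

\textbf{Step 1.} The winding number is nonzero, so we can fix $z_0\in\V$. Put $r_i:=\gamma^{-i}$. For each $j$, choose a frame with $P_j=\{x=0\}$ and $y(z_0)=0$, oriented so that the degree is one. By the hypotheses, \eqref{eq:tail} and Lemma~\ref{lem:small}, there are indices $i_j\to\infty$, with $r_{i_j}$ comparable to $R_j$, such that $\Phi(r_{i_j})\to0$ in these frames.

Iterating Proposition~\ref{prop:decay} gives frames centered at the scales $r_i$, for $i_0\le i\le i_j$, in which
\[
\Phi(r_i)\le2^{i-i_j}\Phi(r_{i_j})+Cr_i^{-2}.
\]
Here $i_0$ is fixed so that $Cr_{i_0}^{-2}\le\Phi_0/2$. Letting $j\to\infty$ along a diagonal subsequence, we obtain for every $i\ge i_0$ a centered frame of degree one with $\Phi(r_i)\lesssim r_i^{-2}$. Consecutive frames differ by a rotation of size $O(r_i^{-1})$. Their axes therefore converge, at the same rate.

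We fix the frame that has the limiting axes and the origin $z_0$. By Lemma~\ref{lem:tilt} and \eqref{eq:X}, for all large $r$ the minimizer is $(r,o(r))$-flat of degree one in this frame, and $X(r)\lesssim r^{k-2}$.

\textbf{Step 2.} By Lemma~\ref{lem:clear}(ii), each entire slice $u(\cdot,y)$ now has finite energy and winding number one. Thus
\[
Y(r):=\int_{K_r}\Big(\int_{\R^2}e(u)\dd x-E_1\Big)\dd y
\]
is nonnegative and nondecreasing, and $X(r)=Y(r)+O(1/r)$. Suppose that $Y\not\equiv0$. Since $s^{1-k}Y(s)\to0$, this function attains a positive maximum on $[j,\infty)$, at a point $s_j$. Then $Y(s_j)\ge c_*>0$ for large $j$, and
\[
Y(s)\le(s/s_j)^{k-1}Y(s_j)\qquad\text{for all }s\ge s_j.
\]

Fix $M\ge8$. There is $L_j=o(s_j)$ such that $u$ is both $(2s_j,L_j)$-flat and $(Ms_j,L_j)$-flat. The corresponding functions $\hat b$ differ by $O(e^{-cs_j})$ on $K_{2s_j}$. Apply Lemma~\ref{lem:main}(ii) at the scale $Ms_j$ with $\theta=M^{-k-2}$. The harmonic map satisfies
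\[
|\nabla h|^2\lesssim(Ms_j)^{-k}X(Ms_j)\lesssim M^{-1}s_j^{-k}Y(s_j)\qquad\text{in }K_{2s_j}.
\]
If $x_0$ is the projection of $h(0)$ onto $\{|x|\le2L_j\}$, it follows that
\[
s_j^{-2}\int_{K_{2s_j}}|\hat b-x_0|^2\lesssim M^{-1}Y(s_j)
\]
for large $j$. Lemma~\ref{lem:main}(i), at the scale $2s_j$ and with $\theta=2^{-k-1}$, now gives
\[
Y(s_j)\le\Big(\frac14+\frac CM\Big)Y(s_j)+o(1).
\]
This is a contradiction when $M$ is large.

Hence $Y\equiv0$. By Theorem~\ref{thm:Mu}, every slice is a vortex and $e_y(u)\equiv0$. In a gauge in which the potential vanishes in the direction of $y$, the configuration is independent of $y$. Thus $u$ is a flat vortex.
\end{proof}

\section{Minimizers with the density of one vortex}

To deduce Theorem~\ref{thm:A}, we show that the monotonicity formula, which is unavailable for $u$, is recovered in the blow-down limit. Let $R_j\to\infty$ satisfy $\sup_jR_j^{-k}\E(u;B_{R_j})<\infty$, and define measures on $B_1$ by
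\[
\mu_j(G):=R_j^{-k}\E(u;R_jG).
\]
After passing to a subsequence, $\mu_j\rightharpoonup\mu$, and the rescaled stress tensors converge to $S_\infty\mu$. Here $S_\infty$ is a bounded matrix field and $\operatorname{div}(S_\infty\mu)=0$.

\begin{proposition}\label{prop:varifold}
The measure $\mu$ is the weight of a stationary rectifiable $k$-varifold in $B_1$. Its density belongs to $\{E_N:N\ne0\}$ almost everywhere, and in particular is at least $E_1$.
\end{proposition}
\begin{proof}
We first prove rectifiability, and then identify the density and the stress.

\textbf{Step 1.} Take $u_0=(1,0)$, and consider the cochain $n$ on the whole lattice. Its coboundary is dual to an integral $k$-cycle. By Lemma~\ref{lem:local}, the mass of this cycle is locally bounded by $C$ times the energy. Let $Z_j$ be the cycle rescaled by $R_j^{-1}$. By the compactness theorem~\cite[4.2.17]{Fe}, a subsequence converges locally in $B_1$, in the integral flat norm, to an integral cycle $Z$. We claim that
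\begin{equation}\label{eq:ac}
\mu(Q_r(z))\lesssim\|Z\|(Q_{3r}(z))\qquad\text{whenever }Q_{3r}(z)\subset B_1.
\end{equation}

As in the proof of the deformation theorem, we may push an integral cycle in a cube radially to the boundary from a suitable center. This exhibits the cycle, inside the cube, as the boundary of a current whose mass is at most $C$ times the side length times the mass of the cycle. Combining this with the flat convergence, we find integral currents $Y_j$ such that
\[
\partial Y_j=Z_j\ \text{ in the interior of }Q_{2r}(z),\qquad
\M(Y_j)\lesssim r\|Z\|(Q_{3r}(z))+o(1).
\]
We scale back and deform $Y_j$ onto the dual lattice. As in Lemma~\ref{lem:fill}, we obtain an integer function $g$ with
\[
\sum|n_{aa'}-g_a+g_{a'}|\lesssim R_j^{k+1}\big(r\|Z\|(Q_{3r}(z))+o(1)\big),
\]
where the sum runs over the edges in $R_jQ_{7r/4}(z)$.

Center the cubes $Q_s$ at a lattice point nearest to $R_jz$. By averaging, there is $s\in[\frac54rR_j,\frac32rR_j]$ such that
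\[
\F_s\lesssim R_j^k\big(\|Z\|(Q_{3r}(z))+o(1)\big),\qquad
\Delta_s+\E(u;T_s)=O(R_j^{k-1}).
\]
Lemma~\ref{lem:glue} proves \eqref{eq:ac}. Covering open sets by small cubes, we conclude that $\mu\le C\|Z\|$. Hence $\mu$ is $k$-rectifiable.

\textbf{Step 2.} At $\mu$-almost every point $z$, the measure $\mu$ has a tangent $\vartheta\mathcal H^k|_P$, where $P$ is a $k$-plane and $0<\vartheta<\infty$, and $z$ is a Lebesgue point of $S_\infty$. A diagonal argument gives centers and radii $r_j\to\infty$ for which the rescaled energy of $u$ converges to $\vartheta\mathcal H^k|_P$. We may also arrange that the rescaled stress converges to $S_\infty(z)\vartheta\mathcal H^k|_P$.

By Lemma~\ref{lem:clear}(i), $u$ is $(r_j,o(r_j))$-flat in the frames with these centers and with $P=\{x=0\}$. The degrees are bounded, since $|\mathcal J|\lesssim e$. We may therefore assume that they all equal some $N$. Lemma~\ref{lem:small} gives $\vartheta=E_N$, so that $N\ne0$. By \eqref{eq:omega}, it also gives $\int_{Q_{r_j/2}}e_y(u)=o(r_j^k)$.

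It follows from \eqref{eq:stress} that the tangential block of $S_\infty(z)$ is the identity and that its mixed blocks vanish. Since $S_\infty(z)\mathcal H^k|_P$ is divergence free, the normal block vanishes as well. Thus $S_\infty(z)$ is the orthogonal projection onto $P$. The identity $\operatorname{div}(S_\infty\mu)=0$ is then precisely the stationarity of the varifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\V=\emptyset$, then $u$ is a vacuum by Lemma~\ref{lem:clear}(ii). Otherwise we may assume that $0\in\V$, since the lower limit in the hypothesis does not depend on the center. Let $R_j$ realize this lower limit, and let $\mu$ be as above. Lemma~\ref{lem:clear}(i) gives $0\in\operatorname{spt}\mu$, and $\mu(B_1)\le(1+\varepsilon_0)E_1|B_1^k|$.

By Proposition~\ref{prop:varifold}, the varifold with weight $\mu/E_1$ is stationary and has density at least one almost everywhere. For small $\varepsilon_0$, Allard's theorem (\cite{Al}, \cite[Theorem 24.2]{Si}) shows that its support is a smooth submanifold near the origin. The density is constant there by the constancy theorem. Thus $\mu$ has a tangent $\vartheta\mathcal H^k|_P$ at the origin, and the monotonicity formula for stationary varifolds gives $E_1\le\vartheta\le(1+\varepsilon_0)E_1$.

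As in Step~2 above, there are radii $r_j\to\infty$ such that $\E(u;Q_{2r_j})=O(r_j^k)$ and $u$ is $(r_j,o(r_j))$-flat about $P$, of some degree $N\ne0$. The mean energy of the slices of $\tilde u$ over $K_{r_j/2}$ tends to $\vartheta$. If $\varepsilon_0E_1<\delta_0$, then some slice has energy at most $E_1+\delta_0$, and Proposition~\ref{prop:stab} gives $|N|=1$. The hypotheses of Theorem~\ref{thm:B} are satisfied, and so $u$ is a flat vortex.
\end{proof}

\end{document}
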